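\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\HFL}{\widehat{\mathit{HFL}}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}

\title{Floer homology and the finiteness of $L$-space knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-sphere contains only finitely many $L$-space knots of any given genus, as conjectured by Hedden and Watson. In particular, each lens space arises by Dehn surgery on only finitely many knots. The proof studies surgery along curves in the fiber surface. It uses a non-vanishing theorem, which detects periodic orbits of the monodromy in knot Floer homology, together with a version of Property R for two-component links in $L$-spaces.
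\end{abstract}

\maketitle

\section{Introduction}

A rational homology sphere $M$ is an \emph{$L$-space} if $\HFhat(M)$ has dimension $|H_1(M;\Z)|$. A non-trivial knot in $S^3$ is an \emph{$L$-space knot} if some positive Dehn surgery on it is an $L$-space. We prove a conjecture of Hedden and Watson \cite[\S6]{HW}, stated here in the form given to it by Baker and Motegi \cite[Conjecture 1.2]{BM1}:

\begin{theorem}\label{thm:main}
For each $g$, there are only finitely many $L$-space knots of genus $g$.
\end{theorem}

Lens spaces are $L$-spaces, and the slope of an $L$-space surgery bounds the genus of the knot. The theorem therefore has the following consequence.

\begin{cor}\label{cor:lens}
Let $M$ be a lens space, or more generally an $L$-space. Then only finitely many knots in $S^3$ have a Dehn surgery homeomorphic to $M$.
\end{cor}

Kronheimer, Mrowka, Ozsv\'ath and Szab\'o \cite{KMOS} proved that $S^3_r(K)\cong S^3_r(U)$ forces $K$ to be the unknot $U$, and they bounded the genus of a knot with a given lens space surgery. Greene \cite{Greene} determined which lens spaces occur. The Berge conjecture would imply Corollary~\ref{cor:lens} for lens spaces; it is known for knots of genus at most five \cite{SS} and for knots of tunnel number one \cite{LMP}. Some hypothesis on $M$ is needed, by the examples of Osoinach \cite{Os}.

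Theorem~\ref{thm:main} was known for $g=1$ by Ghiggini \cite{Gh}, and for $g=2$ by Farber, Reinoso and Wang \cite{FRW}. Baker and Motegi \cite{BM1,BM2} treated families obtained by twisting one knot along an unknot. Schmalian and Sivek \cite{SS} treated hyperbolic knots whose invariant foliations have only even-pronged singularities. The case in which no curve is disjoint from its image under the monodromy follows from work of Aougab, Futer and Taylor \cite{AFT}, combined with \cite{NiFix,GS}. On the other hand, there are infinitely many fibered knots with the same knot Floer homology \cite{HW}, and infinitely many strongly quasipositive fibered knots with the Alexander polynomial of a fixed torus knot \cite{MS}.

The proof has the following shape. An $L$-space knot is fibered, and its knot Floer homology has dimension at most one in each Alexander grading. An infinite sequence of monodromies has a subsequence which differs from a fixed map by large mapping classes supported on fixed subsurfaces. Our first key result, a \emph{non-vanishing theorem}, shows that such a subsurface produces two independent Floer classes in one grading, unless it is an annulus or a one-holed torus. In these two cases the periodic orbits can cancel in Floer homology. We then pass to the first grading in which surgery along the subsurface has non-zero homology. There the obstacle is that two different curves may become parallel after surgery on either one. Our second key result, an \emph{annulus theorem}, shows that in an $L$-space such curves were parallel to begin with.

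Several ideas are borrowed. Subsurface projections were related to fixed points, and hence to the next-to-top knot Floer group, in \cite{AFT}; the surgery triangle along a curve in the fiber was used for that group in \cite{MS}. The composite map in the non-vanishing theorem is modelled on the Cardy relation of symplectic topology. The thinning move is the weak reduction of Casson--Gordon \cite{CG} and Scharlemann--Thompson \cite{ST}, in a circular setting. The annulus theorem extends to two components the arguments of Ni \cite{NiSph} and Hom--Lidman \cite{HL} about non-separating spheres.

\subsubsection*{Outline}
Section~\ref{sec:floer} collects the properties of Floer homology that we need and states the two key results. Section~\ref{sec:simple} reduces Theorem~\ref{thm:main}, for hyperbolic knots, to the case of annuli and one-holed tori. The key results are proved in Sections~\ref{sec:nonvan} and~\ref{sec:annulus}. One-holed tori are excluded in Section~\ref{sec:tori} and annuli in Section~\ref{sec:twists}. Section~\ref{sec:apps} treats satellite knots and gives the applications.

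\subsubsection*{Remark on conventions}
Floer groups have coefficients in $\F=\Z/2$ or an extension of it. Curves on surfaces are simple and closed, and are \emph{essential} if they do not bound disks. We write $i(x,y)$ for geometric intersection number, $\tau_x$ for a Dehn twist, and $T/x$ for the result of compressing a surface $T$ along $x$. We pass to subsequences without changing notation.

\section{Floer homology and level surgeries}\label{sec:floer}

\subsection{The Floer groups}
Let $S$ be a surface of genus $g$ with one boundary component, and let $\varphi$ be a diffeomorphism fixing $\partial S$. The mapping torus $X=X_\varphi$ is the exterior of a fibered knot $K$, and we give it two meridional sutures. A \emph{level curve} $c$ is a curve in a fiber. It has a surface framing $\lambda_c$, and $X(c)$ denotes the result of surgery with this framing. Surgery with slope $1/n$ relative to $\lambda_c$ composes the monodromy with $\tau_c^{-n}$.

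Let $W$ be obtained from $X$ by drilling or surgery along level curves. The class $[S]$ splits its sutured Floer homology into summands $\SFH(W,d)$, which we index so that
\[
\SFH(X,d)=\HFK(K,d-g).
\]
A surface homologous to $S$, with the same boundary, has \emph{degree} $d$ if its Euler characteristic is $\chi(S)+2d$ after spheres are discarded. A $1$-cycle $\zeta$ and a unit $t$ define twisted coefficients, with holonomy $t^{\zeta\cdot\Sigma}$ on a closed surface $\Sigma$.

For curves $x,y$ on a surface $T$, the \emph{block} $\cB(x,y)$ is the sutured manifold obtained from $T\times[0,1]$ by attaching $2$-handles along $x\times0$ and $y\times1$. The following facts are standard; see \cite{Ju1,Ju2,OSprop}, and \cite{NiSph,AL,JZ} for twisted coefficients.

\begin{enumerate}
\item[(F1)] If $W$ contains a surface of degree greater than $d$, then $\SFH(W,d)=0$.
\item[(F2)] If $W$ contains a sphere with non-trivial holonomy, then $\SFH(W)=0$.
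\item[(F3)] The surgery exact triangles for a level curve $c$ preserve $d$. For $1/n$ surgery, the dimension of $\SFH(\cdot,d)$ is $|n|\rho+O(1)$, where $\rho$ is the dimension of $\SFH(W(c),d)$ twisted along the core by an indeterminate.
\item[(F4)] Decomposition along a surface of degree $d$ without closed components computes $\SFH(W,d)$. If every component of $T/x$ and $T/y$ has boundary, and $x,y$ are non-isotopic and in minimal position, then $\SFH(\cB(x,y))$ has basis $x\cap y$, for any twisting. Stacking two such blocks gives the tensor product.
\end{enumerate}

An $L$-space knot is fibered \cite{Gh,NiFib} and strongly quasipositive \cite{He}. It satisfies
\begin{equation}\label{eq:one}
\dim\SFH(X,d)\le1\quad\text{for all $d$}
\end{equation}
by \cite{OSlens}, and its $L$-space surgeries are those of slope $r\ge 2g-1$ \cite{OSrat}.

\begin{lemma}\label{lem:nosphere}
If $c$ is an essential level curve for an $L$-space knot, then $X(c)$ contains no non-separating sphere.
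\end{lemma}

\begin{proof}
Otherwise $c$ is a $0$-framed unknot in $S^3$, by Gabai's theorem \cite{Ga3}. But an essential annulus in a quasipositive surface is quasipositive, and the flat unknotted annulus is not \cite{Ru}.
\end{proof}

\subsection{Thinning}
A \emph{presentation} $(T,c_0,c_1,\theta)$ of a connected manifold $W$ consists of a surface $T$ with one boundary circle, two essential curves, and a diffeomorphism $\theta\colon T/c_0\to T/c_1$, such that $W$ is obtained by closing up $\cB(c_0,c_1)$ with $\theta$. The surface $T$ may have closed components. The \emph{degree} of the presentation is that of $T/c_0$. Thus $X(c)$ has the presentation $(S,c,\varphi(c),\varphi)$ of degree $1$.

Both curves lie on the component of $T$ with boundary. Indeed, a comparison of genera shows that if one does, then so does the other; and if neither did, $W$ would be disconnected. Counting components, we see that both are separating or both are non-separating. Connectedness of $W$ also shows that in the second case $T$ is connected, while in the first case the closed components of $T/c_0$ are parallel non-separating surfaces in $W$, of positive genus.

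If $c_0$ and $c_1$ are disjoint and not isotopic, we can exchange the two handles. This gives the presentation
\[
(T/c_1,\;c_0,\;\theta(c_1),\;\theta),
\]
whose degree is larger by one. We call this move \emph{thinning}. The new curves are essential: otherwise one of $c_0,c_1$ would bound a one-holed torus containing the other, and exactly one of them would separate.

\begin{lemma}\label{lem:count}
If $W$ has a presentation $(T,c_0,c_1,\theta)$ of degree $k$, then $\dim\SFH(W,k)\ge i(c_0,c_1)$, for any twisted coefficients in a field.
\end{lemma}

\begin{proof}
Put $\iota=i(c_0,c_1)$, and suppose $\iota>0$. For non-separating curves, use (F4). For separating curves, we can collapse the parallel closed components and so take $T$ connected. This preserves the summand in question, which is the one where the adjunction inequality is sharp on every component of $T/c_0$. Now $\theta$ lifts to a diffeomorphism $h$ of $T$ with $h(c_0)=c_1$, and the summand is $\SFH(X_h(c_0),1)$. By moving the two disks of the compression along loops when we choose $h$, we can change the class of the core by any element of $H_1(T/c_0)$. The twistings along these cores are Zariski dense among all twistings. By semicontinuity, it is enough to treat the twisting along the core by an indeterminate.

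Ni \cite{NiFix} proved that $\dim\SFH(X_F,1)$ exceeds the least number of fixed points in the free isotopy class of $F$. By (F3), it therefore suffices to find $\iota n-o(n)$ essential fixed point classes of $F=h\tau_{c_0}^n$.

For large $n$, the map $F$ is pseudo-Anosov on the subsurface filled by the $h$-orbit of $c_0$ \cite{Fa}. Its dilatation $\Lambda$ tends to infinity, and $c_0$ is the core of a flat cylinder $C$ across which the two foliations differ by $\nu=n+O(1)$ turns \cite{Ra}. Write the universal cover of $C$ as $\R\times(0,1)$, with deck translation $(1,0)$. Each of the $\iota$ crossings of $F(C)$ with $C$ gives an affine map $A$ of the plane. Whenever the fixed point of $A+(j,0)$, $j\in\Z$, lies in the strip, we obtain a fixed point of $F$, and these are all distinct. Increasing $j$ by one changes the height of the fixed point by $\pm(1+O(1/\Lambda))/\nu$. This gives $\iota n-o(n)$ fixed points. Fixed points of a pseudo-Anosov map lie in distinct essential classes.
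\end{proof}

\subsection{The non-vanishing theorem}
A \emph{piece} of a surface is a connected $\pi_1$-injective subsurface other than a disk or a pair of pants. Two pieces are \emph{disjoint} if they can be isotoped apart and are not isotopic annuli. They are \emph{nested} if they are not disjoint and one can be isotoped into the other. Otherwise they \emph{overlap}. We write $d_Y$ for the distance between subsurface projections to $Y$ \cite{MM}.

Given curves $\alpha,\beta$ on adjacent levels, there are $2$-handle cobordisms
\begin{equation}\label{eq:cardy}
X(\alpha)\longrightarrow X(\alpha,\beta)\longrightarrow X(\beta).
\end{equation}
The first performs the surgery on $\beta$, and the second undoes the surgery on $\alpha$. Attaching the handles in the other order shows that the composite factors through $X$.

\begin{theorem}\label{thm:nonvan}
For each $g$ there is a constant $D$ with the following property. Let $Y\subset S$ be a non-annular piece, and put $Y_j=\varphi^j(Y)$. Suppose that $Y_0,\dots,Y_{k-1}$ are pairwise disjoint, that $Y_k$ overlaps $Y$, and that
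\[
d_Y(\partial Y_{-k},\partial Y_k)\ge D.
\]
If $Y$ is a one-holed torus, suppose also that $k=1$. Then there are curves $\alpha,\beta\subset Y$, and a $1$-cycle $\delta$ disjoint from them, such that the composite \eqref{eq:cardy} has rank at least $2$ on $\SFH(\cdot,k)$, twisted along $\delta$ by an indeterminate. In particular, $\dim\SFH(X,k)\ge2$.
\end{theorem}

This holds for every monodromy $\varphi$, whatever the ambient three-manifold.

\subsection{The annulus theorem}
For disjoint framed knots $c,c'$ in a three-manifold $M$, write $c'\le c$ if $\lambda_{c'}$ bounds a disk in the exterior of $c'$ in $M(c)$. Parallel knots satisfy $c\le c'\le c$.

\begin{theorem}\label{thm:annulus}
Let $c,c'$ be disjoint, oriented, framed, null-homologous knots in an $L$-space $M$, with $\lambda_c+\lambda_{c'}=0$ in the homology of their exterior. If $c\le c'\le c$, then the class of a Seifert surface for $c\cup c'$ has Thurston norm zero.
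\end{theorem}

\begin{cor}\label{cor:annulus}
Let $c,c'$ be essential level curves for an $L$-space knot, with $\lambda_c=\pm\lambda_{c'}$ in the homology of their exterior in $X$. If $c\le c'\le c$ in two different $L$-space fillings of $X$, then $c'$ is isotopic in $S$ to $\varphi^n(c)$ for some $n$.
\end{cor}

\begin{proof}
The exterior of $c\cup c'$ in $X$ is irreducible. At most one filling of $\partial X$ lowers the norm of a class represented away from $\partial X$ \cite[Corollary 2.4]{Ga2}. So the Seifert class has norm zero in this exterior, and $c$ and $c'$ cobound an annulus. They are thus conjugate, up to inversion, in $\pi_1(S)\rtimes\Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} in the simplest cases}\label{sec:simple}

\subsection{Words}
A sequence $\psi_i$ of mapping classes of a piece $Y$, relative to its boundary, is \emph{divergent} if $d_Y(x,\psi_ix)\to\infty$ for a fixed arc $x$. If $Y$ is not an annulus, we also require the fractional Dehn twist coefficients of $\psi_i$ along $\partial Y$ to be bounded. A divergent sequence then moves projections to any piece disjoint from $Y$ by a bounded amount.

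A \emph{word} is a list of pieces $Y_1,\dots,Y_m$, with a divergent sequence $\psi_j=(\psi_{j,i})$ on each $Y_j$. We usually suppress the index $i$.

\begin{lemma}\label{lem:word}
Every sequence $g_i$ of mapping classes of a piece $Y$ has a subsequence of the form $\psi_1\cdots\psi_mf$, for a word in $Y$ and a fixed $f$. At most one entry of the word is $Y$, and none is if $d_Y(x,g_ix)$ is bounded.
\end{lemma}

\begin{proof}
If $d_Y(x,g_ix)$ is unbounded, split off powers of the boundary twists. If it is bounded and $Y$ is not an annulus, join a fixed curve to its image by a path of bounded length in the curve graph. There are finitely many orbits of vertices and edges. So $g_i$ is a product of boundedly many factors, each taken from a finite set or from the stabilizer of one of finitely many curves. Up to finite index, such a stabilizer is generated by commuting mapping class groups of smaller pieces. Apply induction, and move the fixed factors to the right by conjugation.
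\end{proof}

Suppose two entries of a word are nested, and all entries between them are disjoint from the smaller one. Then we can \emph{merge} them: commute the smaller factor up to the larger, multiply, and apply Lemma~\ref{lem:word}. Count the entries with each value of $3\,\mathrm{genus}(Y_j)+|\partial Y_j|$, and order these counts lexicographically, largest value first. Merging lowers this complexity. (A power of a Dehn twist inside a non-annular piece is simply absorbed: it changes $d_Y(x,\psi x)$ and the twist coefficients by bounded amounts.) A word is \emph{reduced} if no merge is possible.

Let $\prec$ be the partial order generated by setting $j\prec l$ when $j<l$ and $Y_j,Y_l$ are not disjoint. Put $Y_j^i=\psi_1\cdots\psi_{j-1}(Y_j)$. The next lemma is a variant of an argument of Clay, Leininger and Mangahas \cite{CLM}.

\begin{lemma}\label{lem:align}
Let $j<l$ be entries of a reduced word. If they are incomparable, then $Y^i_j$ and $Y^i_l$ are disjoint. If $j\prec l$, then $Y^i_j$ and $Y^i_l$ overlap for large $i$, and the projection of $\psi_{j+1}\cdots\psi_{l-1}(\partial Y_l)$ to $Y_j$ stays bounded. If $j\prec l\prec n$, then
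\[
d_{Y_l^i}(\partial Y^i_j,\partial Y^i_n)\to\infty.
\]
\end{lemma}

\begin{proof}
Factors which do not lie between $j$ and $l$ in the order $\prec$ can be commuted out to the left or right. This proves the first assertion. For the second, it lets us assume that every intermediate entry lies between $j$ and $l$. If there are none, then $Y_j$ and $Y_l$ overlap because the word is reduced. Otherwise $Y_{j+1}$ overlaps $Y_j$ for the same reason. By induction and the divergence of $\psi_{j+1}$, the curves $\psi_{j+1}\cdots\psi_{l-1}(\partial Y_l)$ are far from $\partial Y_j$ in $Y_{j+1}$. They therefore cross $\partial Y_j$, and Behrstock's inequality \cite{Be} puts their projection to $Y_j$ near $\partial Y_{j+1}$. The last assertion follows by applying the second to the word and to its inverse.
\end{proof}

\subsection{Exploiting the non-vanishing theorem}
From now until the end of Section~\ref{sec:twists}, our aim is to contradict the assumption that there are infinitely many hyperbolic $L$-space knots of some genus $g\ge2$.

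Among all sequences of distinct such knots, and all choices of their monodromies within conjugacy classes, choose an expression
\[
\varphi_i=\psi_1\cdots\psi_mf
\]
of least complexity. Then $m\ge1$. Extend the word in both directions by setting $Y_{j+m}=f(Y_j)$ and $\psi_{j+m}=f\psi_jf^{-1}$, so that $Y^i_{j+m}=\varphi_i(Y^i_j)$. Write $X_i$ for the mapping torus of $\varphi_i$.

\begin{prop}\label{prop:template}
The extended word is reduced, and each $Y_j$ is an annulus or a one-holed torus.
\end{prop}

\begin{proof}
Suppose some entry is $S$. By minimality $m=1$, and the least displacement of $\varphi_i$ on the curve graph tends to infinity. Only finitely many conjugacy classes have bounded dilatation, so the number of fixed points tends to infinity by \cite[Theorem 1.1]{AFT}. This contradicts \cite{NiFix} and \eqref{eq:one}.

No entry is a collar of $\partial S$. Indeed, by minimality there could be only one, and its exponent would be bounded, because the fractional Dehn twist coefficient is a quasimorphism \cite{IK} and is bounded for knots in $S^3$ \cite{KR}.

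A merge between entries with different indices modulo $m$ would lower the complexity, after conjugation. If the entries $j$ and $j+km$ could be merged, then $\varphi_i^k$ would preserve $Y_j^i$, which is impossible for a pseudo-Anosov map. So the word is reduced.

Finally, suppose $Y_j$ is neither an annulus nor a one-holed torus. Its translates cannot all be disjoint, so there is a least $k>0$ with $j\prec j+km$. By Lemma~\ref{lem:align}, Theorem~\ref{thm:nonvan} applies to $Y^i_j$ for large $i$. This contradicts \eqref{eq:one}.
\end{proof}

In particular, for large $i$, no power of $\varphi_i$ carries one of $Y_1^i,\dots,Y_m^i$ to another. To see that one threshold for $i$ serves for all powers, note that the bounds in Lemma~\ref{lem:align} are uniform for a periodic word. Each step of its proof compares two consecutive entries of a chain, and their indices differ by a bounded amount.

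\section{Proof of the non-vanishing theorem}\label{sec:nonvan}

Put $h=\varphi^k$. We first find a horseshoe for $h$ and two curves through two of its fixed points. We then drill out transverse loops, until each of the two orbits is alone in its $\SpinC$ structure.

\subsection{The horseshoe}
Choose $\varphi$ so that $Y_0,\dots,Y_{k-1}$ are disjoint as sets and $\partial Y_k$ meets $\partial Y$ minimally, with parallel boundary components disregarded. Let $A^\pm$ be the system of essential arcs and non-peripheral curves in $\partial Y_{\pm k}\cap Y$. We are free to precompose $h$ with an isotopy of $Y$. In this way we put $A^-$ in minimal position with $A^+$, allowing endpoints to slide on $\partial Y$.

\begin{lemma}\label{lem:rect}
Given $r$, if $D$ is large enough, there are a rectangle $B\subset Y\cap Y_k$ with top and bottom on $A^+$, and an essential arc $a\subset Y$ in minimal position with $A^+$, with these properties. The set $a\cap B$ consists of at least $r$ vertical arcs, including the two sides of $B$; and $h^{-1}(B)$ is isotopic in $Y$ to a neighborhood of $a$.
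\end{lemma}

\begin{proof}
Let $e$ be a component of $A^+$. The regions of $Y\setminus(A^+\cup A^-)$ which are not rectangles have a total number of sides bounded in terms of $g$, by an Euler characteristic count. So $e$ is a union of boundedly many subarcs $b_j$, each of which either misses $A^-$ or is the top of a row of rectangles $B_j\subset Y\cap Y_k$.

If the bottom of $B_j$ lies on $A^+$, let $a_j$ be the preimage under $h$ of a vertical side. This is an essential arc of $Y$, disjoint from $A^-$. In the other cases, let $a_j$ be any component of $A^-$; it meets $b_j$ at most twice. The $a_j$ are pairwise disjoint or equal, and an isotopy supported off $A^-$ puts them in minimal position with $A^+$.

Suppose each $a_j$ meets $b_j$ fewer than $r$ times. Push all the $a_j$ off longer and longer initial segments of $e$, as in Hatcher's surgery flow \cite{Ha}. (If $e$ is closed, precede it by an arc from $\partial Y$ which misses the $a_j$.) The descendants of the $a_j$ remain disjoint, and each $a_j$ always has an essential descendant. While we traverse $b_j$, the descendants of $a_j$ change fewer than $r$ times, each time to disjoint arcs. At the end they all miss $e$. This bounds $d_Y(A^-,A^+)$ in terms of $g$ and $r$.

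So for large $D$ some $a=a_j$ crosses $B_j$ at least $r$ times. Let $B$ be the part of $B_j$ between the outermost crossings.
\end{proof}

\begin{lemma}\label{lem:curves}
After an isotopy of $\varphi$, there are non-peripheral curves $\alpha,\beta\subset Y$ and fixed points $p_1,p_2$ of $h$ such that:
\begin{enumerate}
\item[(i)] the curves $\alpha,\beta,h\alpha,h\beta$ are pairwise in minimal position;
\item[(ii)] all four pass through each $p_s$, and their tangent lines occur in the cyclic order $h\alpha,\alpha,\beta,h\beta$, in the same sense for $s=1,2$;
\item[(iii)] each of the eight sectors at $p_s$ contains periodic points of $h$, arbitrarily near $p_s$, whose orbits stay in $Y$ and miss $\alpha\cup\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The arc $a$ and the components of $\partial Y$ that it meets span a pair of pants. Let $\gamma$ be the union of its non-peripheral boundary curves. Then $\gamma$ crosses $B$ vertically, with at most two strands of $a$ between consecutive strands. The same construction applied to $e$, or $e$ itself if it is closed, gives a curve $\eta$ which runs horizontally through $B$ and meets $\gamma$ minimally.

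Take $r$ large. Choose points $p_1,p_2$ of $a$ on this horizontal segment of $\eta$, in different components of $B\setminus\gamma$ and with strands of $\gamma$ on both sides. Choose them so that their strands are not among the first two or last two components of $a\cap B$, either in the order along $a$ or in the order along $B$.

Put $\alpha=\tau_\gamma^N(\eta)$ and $\beta=\tau_\gamma^{-N}(\eta)$ with $N$ large, perturbed to cross at each $p_s$. In the universal cover, their lifts through $p_s$ follow $\eta$ to the two adjacent lifts of $\gamma$, and then run far along these, like the two diagonals of a quadrilateral. So they meet each other once. They meet the lifts of the top of $B$, the bottom of $B$ and the strand of $a$ through $p_s$ once each, and they miss the lifts of $a$ containing the sides of $B$.

It follows that a smallest bigon among $\alpha,\beta,a,A^+$ never contains a point $p_s$. We can thus remove all these bigons without moving the $p_s$. An arc of $\alpha$ or $\beta$ entering $B$ through a vertical side must then cut off a corner of $B$, and we push it out. Now $(\alpha\cup\beta)\cap B$ consists of arcs from top to bottom, which we make transverse to the horizontal. At $p_s$ the two curves have slopes of opposite signs.

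Arrange that $h^{-1}(B)$ is a very thin neighborhood of $a$, which $h$ maps onto $B$ as a linear horseshoe, expanding horizontally. After moving $p_1,p_2$ slightly, with the curves, we can take them to be fixed points. Then (ii) holds. By the choice of strands, the invariant Cantor set accumulates on $p_s$ in all four quadrants. So (iii) holds after a generic perturbation of the curves.

Each arc of $(h\alpha\cup h\beta)\cap B$ is nearly horizontal, and meets each arc of $(\alpha\cup\beta)\cap B$ once. The corresponding lifts meet nowhere else: the lift of $\alpha$ or $\beta$ meets the lift of $Y_k$ only in that arc, and the lift of $h\alpha$ or $h\beta$ crosses the lift of $B$ only once. So no bigon between these two pairs of curves has a corner in $B$, and a smallest one misses $B$. We remove the bigons by postcomposing $h$ with an isotopy supported off $B$ and off $Y_1,\dots,Y_{k-1}$. This gives (i).
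\end{proof}

\subsection{Drilling}
If $k>1$ then $Y$ is not a one-holed torus, so $Y/\alpha$ has no disk component. Hence the complement of $Y_1\cup\dots\cup Y_{k-1}$ is $\pi_1$-injective in
\[
T=S/(\varphi\alpha\cup\dots\cup\varphi^{k-1}\alpha).
\]
Thinning $k-1$ times gives a presentation of $X(\alpha)$ of degree $k$ on $T$, with curves $\alpha$ and $h\alpha$ still in minimal position. The knot $\beta$ is carried along, and becomes the level curve $h\beta$ in this block. In the same way, $X(\beta)$ is presented by $\cB(\beta,h\beta)$, which contains the level curve $\alpha$.

Let $\cK\subset X$ be the complex swept out by $\alpha\cup\beta$ under the suspension flow in time $k$. Let $U$ be a thin neighborhood of the closed orbits through $p_1$ and $p_2$. The space $U\setminus\cK$ consists of tubes along the flow, one for each quadrant of $\alpha\cup\beta$ at $p_s$, joined through the sectors. By (iii), each tube and each sector is traversed by a closed orbit in $X\setminus\cK$. Adding such orbits to any loop in $U\setminus\cK$ makes it homologous to a link transverse to the fibers.

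We can therefore choose a link $\delta\subset X\setminus\cK$, transverse to the fibers and passing through every sector, whose components span the image of $H_1(U\setminus\cK)$ in $H_1(X\setminus\cK)$. Having chosen $\delta$, perturb $h$ near $p_s$ to put the four curves in general position. Near $p_s$ we obtain points
\[
x_s\in\alpha\cap h\alpha,\quad y_s\in\alpha\cap\beta,\quad z_s\in\alpha\cap h\beta,\quad x'_s\in\beta\cap h\beta .
\]

Write $W^\circ$ for the exterior of $\delta$ in $W$, with two meridional sutures on each new torus. The thinning can be done in the complement of $\delta$, and $\delta$ punctures every component of the resulting surfaces. Decomposing along them gives the blocks above on punctured surfaces, with two extra parallel sutures for each component of $\delta$. The extra sutures tensor the Floer homology with a space $V$ of dimension $2^{|\delta|}$ \cite[Proposition 9.2]{Ju2}. Apart from this factor, (F4) gives the following bases in degree $k$:
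\[
X(\alpha)^\circ:\ \alpha\cap h\alpha,\qquad
X(\alpha,\beta)^\circ:\ (\alpha\cap\beta)\times(\alpha\cap h\beta),\qquad
X(\beta)^\circ:\ \beta\cap h\beta .
\]

Relative $\SpinC$ structures give these groups a common affine grading by
\[
H_1(X\setminus\delta;\Q)/\langle\alpha,\beta\rangle,
\]
which is preserved in the surgery triangles. The factor $V$ spreads each generator over a cluster of gradings, differing by sums of meridians of $\delta$. Replacing the components of $\delta$ by $(q,1)$-cables divides these meridians by $q$. So we may suppose that clusters with different centers are disjoint, and we refer to the center as the grading.

As usual, the difference between the gradings of two generators is the class of a cycle of arcs of the four curves which joins them. We have labelled the generators of the middle group twice, by thinning along $\alpha$ and along $\beta$. The two labellings give the same differences and describe the same finite-dimensional graded space. They therefore give each pair $(y,z)$ the same grading.

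\begin{lemma}\label{lem:alone}
The generators $x_s$, $(y_s,z_s)$ and $x_s'$ have the same grading, and no other generator has this grading.
\end{lemma}

\begin{proof}
The small triangles near $p_s$ miss $\delta$, which gives the first claim. Let $\epsilon$ be the cycle joining one of these generators to another generator, and suppose that $\epsilon-m\alpha-n\beta$ bounds a rational chain in $X\setminus\delta$. This chain has zero intersection with every loop in $U\setminus\cK$. So $\epsilon-m\alpha-n\beta$ has zero intersection with every disk in $U$ whose boundary misses $\cK$.

One such disk separates the two ends of $\cK$ where they touch at $p_s$. It shows that the other generator also uses one of $x_s,z_s,x_s'$. The only remaining candidates are the pairs $(y,z_s)$ with $y\ne y_s$. For these, $\epsilon$ is a cycle in $\alpha\cup\beta$ which turns from $\alpha$ to $\beta$ at $y_s$. This is excluded by the two disks which meet $\cK$ in the flow lines of points of $\alpha$ on either side of $y_s$.
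\end{proof}

\begin{lemma}\label{lem:iso}
After possibly exchanging the names of $\alpha$ and $\beta$, the maps induced by $X(\alpha)^\circ\to X(\alpha,\beta)^\circ\to X(\beta)^\circ$ are isomorphisms in the two gradings of Lemma~\ref{lem:alone}.
\end{lemma}

\begin{proof}
The third term in the exact triangle containing the first map comes from the block in which $h\alpha$ is given a left-handed twist along $h\beta$. Draw the twisted curve by resolving the crossings of $h\alpha$ with parallel copies of $h\beta$. It meets $\alpha$ once for each generator $x$ and once for each generator $(y,z)$, with the same gradings. The points $x_s$ and $(y_s,z_s)$ are joined by a bigon if the resolution rounds off the corner of the small triangle. In that case the third term vanishes in their grading. Whether this happens depends only on the cyclic order of the lines $(h\alpha,h\beta,\alpha)$ at $p_s$.

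The same holds for the second map, with a right-handed twist and the lines $(h\beta,\alpha,\beta)$. By (ii), the two triples have opposite cyclic orders. So both bigons exist or neither does. Exchanging $\alpha$ and $\beta$ reverses both orders.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonvan}}
In a Heegaard diagram for $W^\circ$, each component of $\delta$ gives two basepoints. Allow holomorphic polygons to cross one of them, with weight $t$. We obtain complexes and cobordism maps over $\F[[t]]$. At $t=0$ they compute $\SFH(W^\circ)$. Over $\F((t))$ they compute $V\otimes\SFH(W)$, twisted along $\delta$.

For $W=X(\alpha)$, the homology in degree $k$ at $t=0$ has dimension $\dim V\cdot i(\alpha,h\alpha)$. By Lemma~\ref{lem:count}, its dimension over $\F((t))$ is no smaller. So the homology over $\F[[t]]$ is free, and likewise for $X(\beta)$. By Lemma~\ref{lem:iso}, the composite map between these free modules has rank at least $2\dim V$ modulo $t$. Its rank over $\F((t))$ is therefore at least $2\dim V$, as required. The last assertion follows because the composite factors through $X$, and twisting by an indeterminate does not increase dimension. \qed

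\section{Proof of the annulus theorem}\label{sec:annulus}

Suppose the Seifert class has positive norm. Link Floer homology detects the Thurston norm \cite{NiNorm}, so the highest total Alexander grading of $\HFL(M,c\cup c')$ is $\sigma+2$ for some $\sigma\ge0$. Both framings are equal to an integer $\ell$, and the linking number is $-\ell$.

We use the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}, in the generality proved by Zemke \cite{Ze}. It describes the completed complex $\mathit{CF}^-(M(c,c'))$ as a square of complexes, with edges $v+h$ for $c$ and $v'+h'$ for $c'$, and with diagonal homotopies. Each vertex is a product over $\SpinC(M)$ and over Alexander gradings $s=(s_1,s_2)$. The maps $v,v'$ preserve $s$, while $h,h'$ translate it by $(\ell,-\ell)$ and $(-\ell,\ell)$. We need two complements to the formula.

\begin{enumerate}
\item[(a)] Taking the cone in the direction of $c$ gives the surgery complex of the knot $c'\subset M(c)$. This is the sublink formula of \cite{Ze}.
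\item[(b)] Multiply $h$ by $t$, multiply $h'$ by $t'$, and multiply the homotopies by the corresponding monomials. When $t,t'$ are units, the result computes the Floer homology twisted along the two cores. For a knot this is \cite[Theorem 9.23]{OSprop}. The proof in \cite{Ze} treats each component by a local equivalence $\beta_\lambda\simeq\mathrm{Cone}(\theta_\sigma+\theta_\tau)$, where $\theta_\sigma$ and $\theta_\tau$ induce $v$ and $h$. Giving the surgery curve $\beta_\lambda$ holonomy $t$ replaces $\theta_\tau$ by $t\theta_\tau$, so that proof gives the twisted statement for links.
\end{enumerate}

Let $\cC$ be the summand $s_1+s_2=\sigma$ of the weighted complex, taken over $\F[[t,t']]$. The quotient $\cC/(t,t')$ is the total complex of the square of inclusions $v,v'$. At a given $s$ it sees only generators whose two Alexander gradings exceed $s_1$ and $s_2$. So its homology is the top part of $\HFL$, which is finite-dimensional and non-zero. Hence $\cC$ is homotopy equivalent to a finitely generated free complex over $\F[[t,t']]$, and $H(\cC/t')\ne0$.

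\begin{lemma}\label{lem:finite}
The groups $H(\cC/t')$, $H(\cC/t)$ and $H(\cC)$ are finite-dimensional over $\F$.
\end{lemma}

\begin{proof}
The complex $\cC/t'$ is the cone of $v+th$, acting between the cones of $v'$. These have finite-dimensional homology for each $s$, and $v$ is a quasi-isomorphism between them for all but finitely many $s$. The usual truncation thus replaces $v+th$ by a finite matrix over $\F[t]$. At $t=1$, its cone is by (a) the cone of $v'$ for the unknot $c'\subset M(c)$, in Alexander grading $\sigma\ge0$. This is acyclic. So the determinant is non-zero, and $H(\cC/t')$ is finite-dimensional. The same applies to $\cC/t$, because $c\le c'$.

The support of $H(\cC)$ thus meets the two axes only at the origin. If $\ell=0$, then by (b) and (F2) the complex is acyclic after inverting $tt'$: the manifold $M(c,c')$ contains a sphere with holonomy $tt'$, and $1-tt'$ is a unit. If $\ell\ne0$, then $s$ gives $\cC$ a grading in which $t$ and $t'$ have opposite non-zero degrees. The annihilator of $H(\cC)$ is then homogeneous. A homogeneous element which is non-zero modulo $t'$ is a unit times a power of $t$, and similarly with $t,t'$ exchanged. In both cases the support is the origin.
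\end{proof}

The lemma shows that $\dim H(\cC/t'^r)$ is bounded as $r\to\infty$. The next lemma contradicts this, and so completes the proof of Theorem~\ref{thm:annulus}. It is the only place where we use that $M$ is an $L$-space.

\begin{lemma}
We have $\dim H(\cC/t'^r)=r\dim H(\cC/t')$.
\end{lemma}

\begin{proof}
Write $\cC/t'^r$ as the cone of $v+th\colon\mathbb A_r[[t]]\to\mathbb B_r[[t]]$. Here $\mathbb B_r$ is the cone of $v'+t'h'$ for the knot $c'\subset M$, over $\F[t']/t'^r$. On homology, $v'$ and $h'$ become isomorphisms when $U$ is inverted, and their target $\mathit{HF}^-(M)$ has no $U$-torsion. So for each $s$ the kernel of either map is exactly the $U$-torsion, and the same is true of $v'+t'h'$. By the snake lemma, the sequence
\[
0\to H(\mathbb B_{r-1})\to H(\mathbb B_r)\to H(\mathbb B_1)\to0
\]
is exact.

The map $v+th$ is injective on $H(\mathbb A_r)[[t]]$, because its kernel is finite-dimensional by Lemma~\ref{lem:finite} and has no $t$-torsion. It commutes with the connecting homomorphisms, so these vanish for $\mathbb A$ as well. A second application of the snake lemma gives a short exact sequence of the cokernels, which are the groups $H(\cC/t'^r)$.
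\end{proof}

\section{The case of one-holed tori}\label{sec:tori}

We return to the word of Proposition~\ref{prop:template}.

\begin{prop}\label{prop:tori}
No entry of the word is a one-holed torus.
\end{prop}

Let $Y$ be a one-holed torus in a surface $T$ with monodromy $h$. Compression along any non-peripheral curve $u\subset Y$ replaces $Y$ by a disk; call the result $T/Y$. The manifolds $X_h(u)$ and $X_h(u,v)$, for $u,v\subset Y$, are Dehn fillings of a single manifold. It is obtained by surgery on $\partial Y$, followed by cutting along the resulting torus. The cobordisms \eqref{eq:cardy} change its two fillings one at a time.

If $h(Y)$ is disjoint from $Y$, we can therefore thin for all $u$ at once. We obtain a monodromy $h'$ of $T/h(Y)$ with $h'|_Y=h^2|_Y$, and diffeomorphisms
\begin{equation}\label{eq:model}
X_h(u)\cong X_{h'}(u),\qquad X_h(u,v)\cong X_{h'}(u,v).
\end{equation}
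They respect the cobordisms and lower the degree by one.

\begin{lemma}\label{lem:dominate}
Let $Y$ be a one-holed torus among $Y_1,\dots,Y_m$. Then there is a one-holed torus $Y'$ among them and, for each large $i$, a bijection $u\mapsto u'$ between the non-peripheral curves of $Y$ and $Y'$, such that $u'\le u$ in $X_i$ and $\lambda_{u'}=\pm\lambda_u$ in the homology of their exterior. If $Y'=Y$, then $u'\ne u$ for every $u$.
\end{lemma}

\begin{proof}
Rotate the word so that $Y$ comes first. We consider monodromies $h_i=\psi_0\psi_1\cdots\psi_r\theta$ on a surface $T$, with $\theta$ fixed, together with the word
\[
Z_0=Y,\quad Z_1,\ \dots,\ Z_r,\quad Z_{r+1}=\theta(Y).
\]
We start with $T=S$ and $h_i=\varphi_i$. At each stage, discard inessential annuli and merge entries as long as possible. An annulus merged with either end entry is absorbed in $\psi_0$, which stays divergent. We stop if an end entry can be merged with another one-holed torus.

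Suppose we reach a reduced word without stopping. If $0\prec r+1$, then by Lemma~\ref{lem:align} we can apply Theorem~\ref{thm:nonvan} to $h_i$ and $Y$ with $k=1$. By \eqref{eq:model}, the composite \eqref{eq:cardy} for $X_i$ has rank at least $2$ in some degree, contradicting \eqref{eq:one}. So the ends are incomparable. Let $P$ consist of the entries above $Z_0$ in the order $\prec$, and let $P'$ consist of the other interior entries. We can commute $P'$ past $Z_0$ and $P$ past $Z_{r+1}$, and then thin. The new word on $T/Z_{r+1}$ is
\begin{equation}\label{eq:newword}
Z_0,\quad P,\quad\theta(P'),\quad\theta(Z_{r+1}).
\end{equation}
The genus has dropped, so eventually we must stop.

When we stop, a one-holed torus coming from an original entry $Y'$ is parallel to an end entry, with nothing in between. For each $u$, the corresponding curve $u'\subset Y'$ is isotopic in $X_i(u)$, with its framing, to the attaching circle of a handle of the block. So $u'\le u$. Each time the isotopy passes over one of the disks that replaced $Y$, it crosses the core of the surgery twice with opposite signs. So $\lambda_{u'}=\pm\lambda_u$.

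If $Y'=Y$, the two ends are parallel. Then $u'=u$ would give a non-separating sphere in $X_i(u)$, contrary to Lemma~\ref{lem:nosphere}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tori}]
Otherwise the assignment $Y\mapsto Y'$ has a cycle. Take $Y$ on it and fix a large $i$. The framing of a curve $u\subset Y$ in $S^3$ is given by the Seifert form. This form is not antisymmetric on $H_1(Y)$, because its antisymmetrization is unimodular. So the framing takes infinitely many non-zero values.

Start with a curve of non-zero framing, and apply the bijections and their inverses. We get curves $u_s$, $s\in\Z$, all with the same framing, and with $u_{s+1}\le u_s$. Let $M$ be an $L$-space filling of $X_i$. The knot $u_s$ is null-homologous in the rational homology sphere $M(u_{s+1})$, and surgery on it gives $M(u_s)\#(S^1\times S^2)$. Hom and Lidman \cite[Theorem 1.1]{HL} show in this situation that
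\[
\dim\HFhat(M(u_s))\le\dim\HFhat(M(u_{s+1})),
\]
with equality only if $u_s$ is unknotted in $M(u_{s+1})$. Equality must hold for all $s\ll0$. Apply this to two fillings, and choose $s\ll0$ with $u_s\subset Y$. By Corollary~\ref{cor:annulus}, $u_{s+1}$ is a translate of $u_s$ by a power of $\varphi_i$.

Thus $u'=\varphi_i^n(u)$ for infinitely many $u\subset Y$. The exponents $n$ are bounded, because $\varphi_i$ acts loxodromically on the curve graph. So one $n$ serves for two different curves. These fill $Y$, so $\varphi_i^n$ carries $Y$ to $Y'$. This forces $Y'=Y$ and $n=0$, contradicting the last assertion of Lemma~\ref{lem:dominate}.
\end{proof}

\section{The case of annuli}\label{sec:twists}

Every entry is now an annulus. Let $N$ be the exterior of their cores in $X_f$; in this section, ``the curves'' are these cores. Then $X_i$ is obtained from $N$ by filling each curve $c$ with a slope $1/n_c$, where $|n_c|\to\infty$ and the sign of $n_c$ is constant. We shall find a degree $k$ in which the dimension of $\SFH(X_i,k)$ is unbounded.

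\subsection{Supports}
For a set $J$ of curves, let $N_J$ be obtained by filling each $c\in J$ along $\lambda_c$. Then $N_c$ is described by a presentation together with a word $c_0,\dots,c_1$, whose interior entries are the other curves, lying at various levels of the block. From now on $\prec$ is the order generated by essential intersection, so isotopic curves count as disjoint.

As long as $c_0$ and $c_1$ are incomparable and not isotopic, we can thin as in \eqref{eq:newword}. Let $T_c$ be the final surface, and $k(c)$ the final degree. Each of the other curves appears once in $T_c$, possibly as an inessential curve. Put $k=\min k(c)$, and call $c$ \emph{active} if $k(c)=k$.

Let $\cD$ be the degree $k$ summand of the bordered sutured type $D$ structure of $N$ \cite{LOT,Za}. It is defined over a tensor product of copies of the torus algebra. Up to a factor of dimension $2^m$, the Floer homology of a Dehn filling is the homology of
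\[
\Mor\Bigl(\cD,\ \bigotimes\nolimits_cP_c\Bigr),
\]
where the $P_c$ are the type $D$ structures of the solid tori \cite{LOTMor}.

Parametrize each torus so that the $\lambda$ filling, twisted along its core by $t$, is the structure $L_t$ with two generators and $\delta x=(\rho_3+t\rho_1)y$. For one sign of $n$, which we call positive, the $1/n$ filling $S_n$ is then
\begin{equation}\label{eq:zigzag}
\delta x_j=\rho_3y_j+\rho_1y_{j+1}\quad(0\le j<n),\qquad \delta y_0=\rho_{23}y_n .
\end{equation}
For the other sign it is the same zigzag, modified near its ends. The surgery triangle identifies $S_n$, up to homotopy, with the cone of a morphism between $S_0$ and $L_t\otimes\F[t]/(t^{|n|}-1)$.

Filling each $c\in J$ with $L_{t_c}$ gives a type $D$ structure $\cD_J$. Let $\Supp(J)\subset(\overline\F{}^\times)^J$ be the closed set where $\cD_J$ is not contractible. Call $J$ \emph{live} if $\Supp(J)$ is non-empty, and \emph{free} if it is the whole torus. The \emph{class} of a sphere in $N_J$ is its vector of intersection numbers with the cores, in the lattice $\Z^J$ with basis $(e_c)$.

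A type $D$ structure is contractible when its underlying complexes are acyclic, and these compute sutured Floer groups of $N_J$. So (F1), (F2) and the connected sum formula give the following.

\begin{enumerate}
\item[(S1)] Subsets of live sets are live, and subsets of free sets are free. Every member of a live set is active.
\item[(S2)] If $N_J$ contains a sphere of class $v$, then $\Supp(J)\subset\{t^v=1\}$.
\item[(S3)] Suppose $J$ is free and $\lambda_x$ bounds a disk in $N_J$, which caps off to a sphere of class $v$. Then $\Supp(J\cup x)=\{t^v=1\}$. In particular, the class of every sphere in $N_{J\cup x}$ is a multiple of $v$.
\end{enumerate}

In this section, $x\le c$ means that $\lambda_x$ bounds a disk in $N_c$. Say that $J\ni c$ is a \emph{chain in $T_c$} if $J\setminus c$ is totally ordered and lies between $c_0$ and $c_1$.

\begin{lemma}\label{lem:defect}
Let $c\in J$ be active. If $J$ is a chain in $T_c$, then $J$ is free; moreover, some filling of the other curves has non-zero Floer homology in degree $k$ for generic $t$. If $J$ is live, then each incomparable pair in $(J\setminus c)\cup\{c_0,c_1\}$, other than $\{c_0,c_1\}$, exhibits one of the following defects, where $x,y\in J\setminus c$ belong to the pair.
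\begin{enumerate}
\item[(a)] The curve $x$ is inessential, or is parallel to $c_0$ or $c_1$, or bounds a one-holed torus containing one of them. Then $x\le c$, with a sphere of class $e_x+re_c$.
\item[(b)] The curve $x$ is essential on a torus component of $T_c/c_0$ or $T_c/c_1$. There is a sphere whose class is a non-zero multiple of $e_c$.
\item[(c)] The curves $x,y$ are parallel. There is a sphere of class $e_x\pm e_y+re_c$.
\item[(d)] The curve $x$ bounds a one-holed torus in which $y$ is non-separating. There is a sphere of class $e_x+re_c$.
\end{enumerate}
Here $r$ is an integer, and each sphere exists as soon as $c$ and the named curves are filled.
\end{lemma}

\begin{proof}
Suppose $J$ is a chain and $c_0\prec c_1$. Extend it to a maximal chain $c_0=x_0\prec x_1\prec\dots\prec x_{q+1}=c_1$, in which consecutive curves intersect. Twist $n_j$ times along $x_j$, and not at all along the remaining curves. As the $n_j$ tend to infinity one at a time,
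\[
\frac{i(c_0,\tau_{x_1}^{n_1}\cdots\tau_{x_q}^{n_q}c_1)}{n_1\cdots n_q}\longrightarrow\prod_j i(x_j,x_{j+1})>0 .
\]
The claim follows from Lemma~\ref{lem:count} and (F3).

If $c_0\not\prec c_1$, the only chain is $J=\{c\}$. The two ends are then parallel, and they separate by Lemma~\ref{lem:nosphere}. Each filling of $N_c$ is the connected sum of a fibered knot exterior and a closed fibered manifold, and degree $k$ is extremal for both fibrations. So its twisted Floer homology in this degree is non-zero.

Now let $J$ be live. An incomparable pair can be moved to adjacent levels, and $T_c$ can then be compressed along both curves inside $N_J$. By (F1), the resulting surface does not have degree greater than $k$. So one of the compressions is along an inessential curve, or is on a torus component, and it produces a sphere. The possibilities are (a)--(d). The sphere meets the core of $x$ or $y$ once for each side of that curve which it contains, and the two sides have opposite signs. In (b), the torus is non-separating in $X_i(c)$ and $H_2(X_i)=0$, so the class is non-zero.
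\end{proof}

In particular, a free set is a chain in $T_c$ for \emph{each} of its members $c$. The next three lemmas come from comparing these different descriptions of one set.

\subsection{Comparing the surfaces $T_c$}

\begin{lemma}\label{lem:pair}
Suppose $c$ is active and $x\le c$. Then the sphere has class $e_x$, and $c$ is non-separating in $T_x$. The relation $\le$ has no cycles among distinct active curves. If $c$ belongs to a free pair, then $x$ separates $S$.
\end{lemma}

\begin{proof}
By (S3), the pair $\{c,x\}$ is live and not free, so it has a defect (a) or (b) in $T_x$. In case (a) we have $c\le x\le c$, and (S3) shows that the class is $e_x\pm e_c$. By Corollary~\ref{cor:annulus}, a power of $\varphi_i$ carries $c$ to $x$, which is impossible. So we are in case (b), which gives the first assertion.

By Dehn's lemma, the relation $\le$ is transitive. A cycle would thus give $c\le x\le c$, which we have just excluded.

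If $c$ belongs to a free pair, fill the other curves so that the two ends of the presentation on $T_c$ intersect. If they lie in a one-holed torus, the block is the connected sum of a product with a lens space or $S^3$. Otherwise its Heegaard splitting is strongly irreducible, so it is irreducible with incompressible top and bottom \cite{CG}. Surgery on $x$ adds a summand $S^1\times S^2$. In the infinite cyclic cover, every spherical homology class is therefore a $\Z[\Z]$-multiple of the class of this $S^2$.

The sphere from (b) is a non-zero such multiple, and it meets each lift of the core of $c$ algebraically zero times. Since $\Z[\Z]$ is a domain, the same is true of $S^2$, and so of the disk bounded by $x$. Hence $x$ is null-homologous in $S\times\R$.
\end{proof}

\begin{lemma}\label{lem:triple}
Suppose $\{c,a\}$ is free, and $l$ is parallel to and incomparable with $a$ in $T_c$. Then all three pairs in $\{c,a,l\}$ are free, and one of the following holds.
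\begin{enumerate}
\item The sphere has class $e_l\pm e_a\pm e_c$.
\item The sphere has class $e_l\pm e_a$. In $T_a$, the curve $l$ is incomparable with $c$ and bounds a one-holed torus in which $c$ is non-separating. The same holds with $a$ and $l$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Parallel incomparable curves have the same order relations, so $\{c,l\}$ is free. By (S3), every sphere class is a multiple of $v=e_l\pm e_a+re_c$. By Lemmas~\ref{lem:defect} and~\ref{lem:pair}, a live pair which is not free has a sphere class with only one non-zero entry. So $\{a,l\}$ is free. The defect in $T_a$ is thus of type (c), giving $r=\pm1$, or of type (d) with $x=l$, giving $r=0$.
\end{proof}

In case (1) we call $\{c,a,l\}$ a \emph{pants triple}. In case (2) we call $\{a,l\}$ a \emph{toral pair}, and say that it \emph{encloses} $c$.

\begin{lemma}\label{lem:toral}
\begin{enumerate}
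\item Suppose $J$ is free, $a\in J$, and $\lambda_l$ bounds a disk in $N_J$ with class $e_l\pm e_a$. Then $\{a,l\}$ encloses every other $b\in J$, and $\{a,l,b\}$ is not free.
\item Suppose a toral pair $\{a,l\}$ encloses $b$ and $b'$, and $\{a,b,b'\}$ is a free triple. Then $\{a,l\}$ is a maximal free set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S3), the set $J\cup l$ has a defect in $T_b$ whose class is a multiple of $e_l\pm e_a$. It must be of type (c), for the curves $a$ and $l$.

(2) Work in $T_a$, where $l$ bounds a one-holed torus $Z$, and say $b\prec b'$. Every curve in a chain of intersections from $b$ to $b'$ is incomparable with $l$, and so lies in $Z$. These curves fill $Z$. Suppose $\{a,l,x\}$ is free, say with $l\prec x$. The first curve after $l$ in a chain of intersections from $l$ to $x$ crosses $\partial Z$, so it crosses one of the curves which fill $Z$. It comes later than that curve, since the latter is incomparable with $l$. Hence $b\prec x$, and $\{a,b,x\}$ is free. By (1), the set $\{a,l,x\}$ is not free, a contradiction. The case $x\prec l$ is the same, using $b'$.
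\end{proof}

Say that $l\notin J$ is \emph{tied} to a free set $J$ if $\Supp(J\cup l)$ has Zariski dense image in $\Supp(J)$. Tied curves are the ones whose twisting could cancel the twisting along $J$.

\begin{prop}\label{prop:select}
There is a non-empty free set $J$ such that either no curve is tied to $J$, or exactly one curve $l$ is tied to $J$ and $J\cup l$ is a pants triple.
\end{prop}

\begin{proof}
Fix an active curve $c$ and a free set $J_0\ni c$ whose other members separate $T_c$. Among the free sets $J\supset J_0$, first maximize the number of members of $J\setminus c$ which separate $T_c$, and then maximize $|J|$.

Let $l$ be tied to $J$. Then $J\cup l$ is live and not free, and by (S2) the class of each of its defects involves $e_l$. If all the defects were of type (d), we could replace the members of $J$ incomparable with $l$ by $l$ itself. This would give a chain containing $J_0$ with more separating curves. So one of the following holds:
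\begin{enumerate}
\item[(A)] $l\le c$;
\item[(B)] for some $a\in J\setminus c$, the pair $\{a,l\}$ is toral and encloses $c$;
\item[(C)] for some $a\in J\setminus c$, the set $\{c,a,l\}$ is a pants triple.
\end{enumerate}
In case (C) we have $J=\{c,a\}$, since for any further $b\in J$ no defect in $T_b$ has class $e_l\pm e_a\pm e_c$. If (C) holds for two curves $l$ and $l'$, then they are parallel and incomparable in $T_c$, and the coefficient of $e_c$ in their class is even. They then form a toral pair enclosing $c$.

It remains to choose $c$ and $J_0$. If there is no free pair, take $J_0=\{c\}$ with $c$ minimal for $\le$. Then nothing is tied to $J=\{c\}$. If some active curve $c$ separates $S$, take $J_0=\{c\}$. This curve is never non-separating in a surface $T_x$, so (A) and (B) do not occur, and (C) occurs at most once.

Suppose from now on that neither of these situations holds. By Lemma~\ref{lem:pair}, there is no relation $x\le c$ with $c$ in a free pair. If there is no toral pair, take $J_0=\{c\}$ for any $c$ in a free pair. Again only (C) can occur, and at most once.

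Otherwise, take $J_0$ to be a toral pair $\{c,c'\}$, chosen to be a maximal free set if possible. Let $b$ be a curve that it encloses. We claim that no $l$ is tied to $J$.

In case (B), the curve $c$ is non-separating in $T_a$, whereas it separates $T_{c'}$. So $a\ne c'$, and $\{c,c'\}$ is not maximal. But $\{a,l\}$ encloses both $c$ and $c'$, and is maximal, by Lemma~\ref{lem:toral}. This contradicts our choice.

In case (C), the curve $l$ is parallel to $c'$ in $T_c$. So it too bounds the one-holed torus containing $b$, and is incomparable with $b$. Thus $\lambda_l$ bounds a disk in $N_{\{c,b\}}$, with class $e_l+re_c$ and $r$ even. The defect in $T_b$ shows that $|r|\le1$, so $r=0$. The defect in $T_l$ is then of type (b). As $\{l,c\}$ is free, it is a defect of the pair $\{l,b\}$, with class a multiple of $e_l$. Viewing this pair in $T_b$, we find $l\le b$. This is impossible, since $\{b,c\}$ is free.
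\end{proof}

\subsection{Growth}

\begin{prop}\label{prop:growth}
The dimension of $\SFH(X_i,k)$ tends to infinity.
\end{prop}

\begin{proof}
Take $J$ as in Proposition~\ref{prop:select}. Let $J^+$ be $J$ together with the tied curve, if there is one, and put $\cR=\F[t_c^{\pm1}:c\in J^+]$. Fill each $c\in J^+$ with $L_{t_c}$. Let $C_i$ be the complex over $\cR$ obtained by filling the other curves as in $X_i$, and let $C_0$ be obtained by filling them with $S_0$.

The curves $l\notin J^+$ are not tied to $J$. So there is a non-zero polynomial $\Delta$ in the variables of $J$ which vanishes on each $\Supp(J\cup l)$. After inverting $\Delta$, the structure $\cD_{J\cup l}$ is contractible at every maximal ideal, hence contractible. So a power of $\Delta$ is null-homotopic on $\cD_{J\cup l}$, and therefore on $\cD_{J^+\cup l}$, by a fixed homotopy.

Using these homotopies and the cone description of $S_n$, change the fillings outside $J^+$ one at a time. We obtain $\cR$-linear chain maps
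\[
F_i\colon C_0\to C_i,\qquad G_i\colon C_i\to C_0,
\]
whose two composites are homotopic to a fixed power $\Delta^s$, and whose matrix entries have \emph{degrees bounded independently of $i$}. The same comparison applies to the filling supplied by Lemma~\ref{lem:defect}. With (S3), it shows that the support of $H(C_0)$ contains the irreducible variety $\mathcal V=\Supp(J^+)$, on which $\Delta$ is not identically zero.

Suppose first that $J^+=J$. Choose a cycle $z$ and a cocycle $\zeta$ of $C_0$ with $\zeta(z)\ne0$ in $\cR$. Then $\zeta G_i(F_iz)=\Delta^s\zeta(z)\ne0$; take the coefficient of a monomial which occurs here. Over $\F$, the structure $L_t\otimes\F[t^{\pm1}]$ is a bi-infinite zigzag, with the exponent of $t$ as the index $j$ in \eqref{eq:zigzag}. So we have a cycle and a cocycle over $\F$ which pair to $1$, and which are supported in a box of bounded size in the zigzag coordinates.

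Every translate of this box which stays away from the ends of the zigzags $S_{n_c}$, $c\in J$, gives a cycle and a cocycle in the complex for $X_i$. Disjoint translates pair to zero. The number of disjoint translates tends to infinity, which proves the proposition in this case.

Now suppose that $J^+=\{a,b,c\}$ is a pants triple. Two of the twisting numbers have the same sign, say $n_a$ and $n_b$. By reversing the orientation of $N$, we may take them to be positive. Changing a parametrization by $-1$ preserves $S_n$ and inverts $t$. So we may also suppose that
\[
\mathcal V=\{t_a=t_bt_c^{\pm1}\}.
\]
All the complexes are defined over $\cR^+=\F[t_a,t_b,t_c^{\pm1}]$. So are $F_i$ and $G_i$, after multiplication by a fixed power of $t_at_b$; we arrange that $F_i$ is divisible by $t_at_b$. Their composite is homotopic to a fixed $\Delta'\in\cR^+$ which does not vanish identically on $\mathcal V$.

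The prime ideal of $\mathcal V$ in $\cR^+$ is contained in $(t_a,t_b)$. So there is a cycle $z$ such that $\Delta'z$ is non-zero in the homology of $C_0$ localized at $(t_a,t_b)$. By Krull's intersection theorem, it is still not a boundary modulo $(t_a^q,t_b^q)$, for some $q$. Choose a cocycle $\zeta$ on this quotient, with values in $\F[t_c^{\pm1}]$, which is non-zero on $\Delta'z$.

The cycle $F_iz$ avoids the generator $y_0$ in the zigzags for $a$ and $b$, so it does not see the arrow $\rho_{23}$ in \eqref{eq:zigzag}. It is thus still a cycle when these zigzags are replaced by $S_{n_a}$ and $S_{n_b}$. Also $L_t\otimes\F[t]/t^q$ is a quotient of $S_n$ for $n>q$, so $\zeta G_i$ pulls back to a cocycle. The two pair non-trivially and have bounded extent in the zigzag for $c$. Translating them along $S_{n_c}$ finishes the proof as before.
\end{proof}

Proposition~\ref{prop:growth} contradicts \eqref{eq:one}. This proves Theorem~\ref{thm:main} for hyperbolic knots.

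\section{Satellite knots and applications}\label{sec:apps}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
The number of JSJ pieces in the exterior of a fibered knot is bounded in terms of the genus. We use induction on this number, for all genera at once. There are finitely many torus knots of each genus, so the case of one piece is done.

Let $K$ be a satellite $L$-space knot of genus $g$, and let $E$ be the JSJ piece containing $\partial X$. Since $K$ is prime \cite{Kr}, $E$ is a cable space or is hyperbolic. Choose another boundary component of $E$. It bounds the exterior of a companion $K'$, whose genus and winding number are at most $g$ because $K$ is fibered. This torus stays incompressible in the $L$-space $S^3_p(K)$ for large $p$.

The gluing theorem of \cite{HRW} says that every slope on the torus then lies in the interior of the set of $L$-space slopes of one of the two sides. Hence $K'$ or its mirror is an $L$-space knot, and by induction there are finitely many choices for $K'$. If $E$ is a cable space, the genus bounds the cabling parameters, and we are done.

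Suppose $E$ is hyperbolic. Replace the exterior of $K'$ by a solid torus, glued along an integer slope $n$. This turns $K$ into a knot $K_n\subset S^3$, of genus bounded in terms of $g$ and $n$. By the gluing theorem again, $K_n$ has a non-trivial $L$-space surgery for all $n$ of one sign.

Among any $1000$ consecutive integer slopes on a cusp, one has normalized length at least $20$. For this $n$, the filling $E(n)$ is hyperbolic and its core is a geodesic of length less than $1$ \cite{HK}. We may thus take $|n|\le1000$, with $K_n$ having fewer JSJ pieces than $K$. By induction there are finitely many choices for $K_n$, and hence for this geodesic. Together with $n$ and $K'$, these data determine $K$ up to finite ambiguity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
If $K$ is non-trivial and $S^3_r(K)\cong M$, then $K$ or its mirror is an $L$-space knot, and $2g(K)-1\le|r|\le|H_1(M;\Z)|$.
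\end{proof}

The corollary applies, for example, to every manifold with finite fundamental group, and to the branched double cover of every non-split alternating link. We also obtain the conjecture in the form in which Hedden and Watson stated it; the equivalence of the two forms is proved in \cite{BM1}.

\begin{cor}
If $K$ is an $L$-space knot, such as a positive torus knot, then only finitely many knots have the same bigraded knot Floer homology as $K$. \qed
\end{cor}

The proof proceeds by contradiction along subsequences, and gives no explicit bound on the number of $L$-space knots of genus $g$.

\end{document}
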